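# Uniform inference in sparse crossed logistic mixed models with non-normal random effects

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop likelihood theory for logistic regression with two crossed random effects when the expected number of observations per row and column is bounded. The random effects may be skewed, multimodal or discrete, provided their tails are light, and their variances may be zero. Individual effects cannot be estimated consistently in this setting, the likelihood is an integral of growing dimension, and the integrand need not be log-concave. We show that the score is nevertheless asymptotically normal, and the model locally asymptotically normal, along every sequence of parameters. Neither the variances nor the mean number of observations per level need be small. Consequently, score-based confidence regions have asymptotically correct coverage uniformly up to the boundary, the maximum likelihood estimator is efficient at interior points, and a one-step estimator gives uniformly valid intervals for single parameters. The main tool is a finite-sample bound on the range of posterior correlations, obtained by adding observations one at a time.

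## 1 Introduction

Binary responses are often classified by two crossed factors, such as customers and products or students and test items, with only a small fraction of the possible pairs observed. Random effects are the usual way to model the resulting dependence. However, they lead to a likelihood that is not a product over independent clusters, so classical theory does not justify the tests and intervals based on it. Two further complications are common. The effects may be far from normal, as when levels fall into latent classes, and their variances may be close to zero.

Let $h(t)=1/(1+e^{-t})$, and consider a table with $n_1$ rows and $n_2$ columns. Suppose that, given the random effects, the responses in the observed cells are independent with

$$
\mathrm P(Y_{ij}=1\mid U,V)=h(x_{ij}^{\mathsf T}\beta+U_i+V_j),\qquad U_i\sim F_{1,\psi_1},\quad V_j\sim F_{2,\psi_2},\tag{1}
$$

where all effects are independent and have mean zero. The goal is inference on $\theta=(\beta,\psi_1,\psi_2)$ as the number of levels, $n=n_1+n_2$, grows. Cells are observed independently with probabilities of order $1/n$. A typical level then has few observations, yet chains of observed cells can connect most of the levels.

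Our main result, Theorem 3, says that the score is asymptotically normal and the log-likelihood asymptotically quadratic under every sequence of parameters. Section 4.3 gives the consequences for confidence regions and maximum likelihood. The results cover normal effects, sub-Gaussian scale families of any shape, latent classes and normal mixtures.

For normal linear mixed models, Ekvall and Bottai (2025) proved uniform normal approximations for the score, with independent clusters or balanced crossed effects. They named non-normal effects and crossed generalized linear mixed models as directions for further work, and we address the two together. Shedden and Ekvall (2026a) treat nuisance parameters in the linear model. Their general theory (Shedden and Ekvall, 2026b) takes asymptotic normality of the score as an assumption. Lyu et al. (2024) allow non-normal effects in balanced linear models.

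For crossed generalized linear mixed models, Jiang (2013) proved consistency of maximum likelihood. Jiang (2025) proved asymptotic normality using a Laplace approximation, which requires many observations per level. The number of observations per latent variable also diverges in the related work of Gao et al. (2026) and Cui and Xu (2026). For sparse data, Graham (2024) and Bellio et al. (2025) study composite likelihoods instead. We are not aware of an earlier limit theorem for the exact likelihood that allows a bounded mean number of observations per level and general non-normal effects, at every parameter value.

## 2 Background on inference with integrated likelihoods

A confidence region has asymptotically correct coverage uniformly on a set if and only if it has correct coverage along every sequence in that set. We therefore let the true parameter depend on $n$ throughout.

In a mixed model, the score is the conditional expectation, given the responses, of a score for more complete data. The latter is typically close to normal. When observations are independent, asymptotic normality survives such conditioning (Le Cam and Yang, 1988). With crossed effects it need not.

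**Example 1.** Suppose the observed cells connect all $n$ levels. Let the effects be independent signs with common mean $\psi\in(-1,1)$, and replace (1) by $Y_{ij}=U_iV_j$. The data determine the effects up to one common sign. If $G$ is the sum of the effects, the likelihood is proportional to $(1-\psi^2)^{n/2}\cosh(G\operatorname{artanh}\psi)$, and the score is

$$
S(\psi)=\{G\tanh(G\operatorname{artanh}\psi)-n\psi\}/(1-\psi^2).
$$

Under $\psi_n=n^{-1/2}$, $n^{-1/2}S(\psi_n)\to\xi\tanh\xi-1$ in distribution, where $\xi\sim\mathrm N(1,1)$. The limit is nondegenerate and bounded below, so it is not normal.

The difficulty in the example is that effects far apart in the design are dependent given the data. Log-concavity of the posterior would limit such dependence, but it is unavailable for multimodal or discrete effects. We shall instead use that the effects enter (1) additively.

## 3 Model and test-statistic

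The parameter set $\Theta\subset\mathbb R^m$ is a product of nondegenerate compact intervals.

**Assumption 1.** For a constant $\lambda\ge1$, cells are observed independently with probabilities $\pi_{ij}\le\lambda/n$, and $\|x_{ij}\|\le\lambda$. The sampling indicators, the array of covariates and the random effects are independent.

The design $\mathcal D$ consists of the observed cells and their covariates, and its distribution does not depend on $\theta$. Let $\ell(\theta)$ be the log-likelihood given $\mathcal D$, let $S(\theta)=\nabla\ell(\theta)$, and let $\mathcal I(\theta)=\operatorname{cov}_\theta\{S(\theta)\mid\mathcal D\}$. Derivatives on the boundary are one-sided. Probabilities include the randomness of $\mathcal D$ unless we condition on it.

Write $F(g)=\int g\,dF$. The next assumption is made for both families of distributions in (1).

**Assumption 2.** Each $F_\psi$ has mean zero, and $\sup_\psi F_\psi(e^{t|u|})<\infty$ for every $t$. Moreover, there is a constant $\kappa$ with the following property. If $d\ge1$, $\log L$ is $d$-Lipschitz, and $g\in C^2(\mathbb R)$ satisfies $\max(|g|,|g'|,|g''|)\le L$, then $\psi\mapsto F_\psi(g)$ is continuously differentiable and

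$$
\|\nabla_\psi F_\psi(g)\|\le e^{\kappa d}F_\psi(L).
$$

No density is required, and the support may move with $\psi$.

**Lemma 1.** *Let $F_\psi$ be a finite mixture, with mean zero, of the distributions of $\mu_s+\tau_s^{1/2}\xi_s$, where each $\xi_s$ has a fixed sub-Gaussian distribution with mean zero. Suppose the weights are positive, and that they, the $\mu_s$ and the $\tau_s\ge0$ are continuously differentiable in $\psi$. Then Assumption 2 holds.*

Proofs are in the Supplementary Material. The next assumption is needed only to keep the information from degenerating.

**Assumption 3.** It holds that $\min(n_1,n_2)\ge n/\lambda$ and $\pi_{ij}\ge1/(\lambda n)$. The $x_{ij}$ are independent draws from a fixed distribution with $\mathsf E(xx^{\mathsf T})$ positive definite. For both families, $\psi\mapsto F_\psi$ is one-to-one, and for every $\psi$ and $w\ne0$ there is a $g\in C_c^\infty(\mathbb R)$ with $w^{\mathsf T}\nabla_\psi F_\psi(g)\ne0$.

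The leading example is the variance components model

$$
U_i=\psi_1^{1/2}\xi_{1i},\qquad V_j=\psi_2^{1/2}\xi_{2j},\qquad \psi_1,\psi_2\in[0,\bar\psi],\tag{2}
$$

where $\xi_{1i}$ and $\xi_{2j}$ have any given sub-Gaussian distributions with mean zero and unit variance. The last condition of Assumption 3 holds here, with $g$ a smooth truncation of $u^2$. It also holds for latent classes with distinct atoms and a regular parameterization. It excludes free shape parameters at points where the variance is zero, since those parameters are then unidentified.

**Theorem 1.** *Under Assumptions 1–3 there is a $c>0$ such that, with probability tending to one, it holds for all $\theta,\theta'\in\Theta$ that $\mathcal I(\theta)\ge cnI_m$ and*

$$
\mathsf E_\theta\big[e^{\{\ell(\theta')-\ell(\theta)\}/2}\mid\mathcal D\big]\le\exp(-cn\|\theta'-\theta\|^2).
$$

When $\mathcal I(\theta)$ is invertible, define $Z(\theta)=\mathcal I(\theta)^{-1/2}S(\theta)$. With $c_{m,1-\alpha}$ the $(1-\alpha)$th quantile of $\chi^2_m$, the score confidence region is

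$$
\mathbb C(\alpha)=\{\theta\in\Theta:\|Z(\theta)\|^2\le c_{m,1-\alpha}\}.
$$

## 4 Approximate distributions

### 4.1 Finite-sample bounds on posterior dependence

View the design as a graph whose vertices are the $n$ levels and whose edges are the observed cells. Let $T_a=U_a$ if level $a$ is a row and $T_a=-V_a$ if it is a column. With $W_a=e^{T_a}-e^{-T_a}$, define

$$
C_{ab}=\operatorname{cov}_\theta(W_a,W_b\mid Y,\mathcal D),\qquad \Gamma_a=\sum_bC_{ab},\qquad\Gamma=\sum_a\Gamma_a .
$$

Let $\omega=\sup_{\theta,a}\operatorname{var}_\theta(W_a)$. Throughout, $K$ denotes constants that depend on neither $n$ nor $\theta$.

**Lemma 2.** *Under Assumption 2, the following hold for every fixed design and every $\theta$. All $C_{ab}$ are nonnegative. If $f(T)$ and $g(T)$ are Lipschitz in each $T_a$, with constants $f_a$ and $g_a$, then*

$$
|\operatorname{cov}(f,g\mid Y)|\le\sum_{a,b}f_ag_bC_{ab}.\tag{3}
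$$

*Moreover, $\mathsf E\Gamma\le\omega n$, $\mathsf E\Gamma^2\le Kn^2$ and $\mathsf EC_{aa}^2\le K$.*

The first two claims come from association (Fortuin et al., 1971; Newman, 1980). The bound on $\mathsf E\Gamma$ holds because conditioning reduces variance on average. Since no terms in $\Gamma$ cancel, posterior covariances are summable on average, whatever the shape of the random effect distributions.

Summability is not enough, since it allows covariances of order $1/n$ between all pairs. To exclude these, we study the effect of one more observation.

**Lemma 3.** *Under Assumption 2, add a cell $(a,b)$ with covariate $x$ to a fixed design. Let $C^+$ be the posterior covariance matrix after its response is observed. Then, for all levels $k$ and $l$,*

$$
\mathsf E(C^+_{kl}\mid Y)\le C_{kl}+2e^{|x^{\mathsf T}\beta|}(C_{ka}C_{lb}+C_{kb}C_{la}).
$$

Thus, on average, new dependence arises only along paths through the new cell. The inequality resembles that of Simon (1980) for Ising models, but it holds after averaging over the new response. We use it in a differential inequality, in the spirit of Aizenman and Newman (1984). Let $\operatorname{dist}$ be graph distance, and define

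$$
R=\sum_{a,b}\{1+\operatorname{dist}(a,b)\}C_{ab},
$$

where the sum is over connected pairs; other pairs have $C_{ab}=0$.

**Theorem 2.** *Under Assumptions 1 and 2, let $\nu$ be an upper bound on $e^{|x_{ij}^{\mathsf T}\beta|}$. For every $n\ge2\lambda$ and $\theta\in\Theta$,*

$$
\mathsf E_\theta\log(1+R/n)\le\log(1+\omega)+8\lambda\nu\omega.
$$

Covariances between levels more than $r$ steps apart sum to at most $R/r$. The theorem therefore says that posterior dependence has short range, for all values of $\lambda$ and of the variances.

### 4.2 Asymptotic normality

Let $N_\rho(a)$ be the number of levels within distance $\rho$ of $a$. Consider first nonrandom designs and parameters $\theta_n$ such that

$$
\sup_n\frac1n\sum_ae^{tN_\rho(a)}<\infty\quad\text{for all }t,\rho,\qquad\qquad R=O_p(n).\tag{4}
$$

Call $M=\sum_aX_a$ a *local sum* if the following hold for some $t$ and $\rho$ not depending on $n$. The term $X_a$ depends only on effects and responses in the subgraph within distance $\rho$ of $a$. Both $|X_a|$ and its Lipschitz constant in each effect are at most $e^{tN_\rho(a)}$.

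**Proposition 1.** *Suppose Assumption 2 and (4) hold and the covariates are bounded. Let $M$ be a local sum and $v_n=\mathsf E\{\operatorname{var}(M\mid Y)\}/n$. Then, for every real $t$,*

$$
\mathsf E\big[e^{\mathrm it\{M-\mathsf E(M\mid Y)\}/\sqrt n}\mid Y\big]-e^{-t^2v_n/2}\to0
$$

*in probability. Also, $\mathsf Ee^{\mathrm it(M-\mathsf EM)/\sqrt n}-e^{-t^2\operatorname{var}(M)/(2n)}\to0$.*

The normal approximation uses the method of Tikhomirov (1980); see Goldstein and Wiroonsri (2018) for related bounds under association. What matters here is that the conditional variance is asymptotically nonrandom. The part of $M$ not explained by the data is then asymptotically independent of the data, which forces $\mathsf E(M\mid Y)$ to be asymptotically normal.

**Theorem 3.** *Under Assumptions 1 and 2, let $(\theta_n)$ be any sequence in $\Theta$. The following hold under $\theta_n$.*

*(i) For every $t\in\mathbb R^m$,*

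$$
\mathsf E\big\{e^{\mathrm it^{\mathsf T}S(\theta_n)/\sqrt n}\mid\mathcal D\big\}=e^{-t^{\mathsf T}\mathcal I(\theta_n)t/(2n)}+o_p(1).
$$

*(ii) If $(\delta_n)$ is bounded and $\theta_n'=\theta_n+n^{-1/2}\delta_n\in\Theta$, then the distributions under $\theta_n$ and $\theta_n'$ are mutually contiguous, and*

$$
\ell(\theta_n')-\ell(\theta_n)=n^{-1/2}\delta_n^{\mathsf T}S(\theta_n)-\frac{1}{2n}\delta_n^{\mathsf T}\mathcal I(\theta_n)\delta_n+o_p(1).
$$

The theorem has no exceptional parameter values and does not need Assumption 3. In (2), either or both variances may tend to zero at any rate.

### 4.3 Confidence regions and maximum likelihood

The following corollary is immediate from Theorems 1 and 3(i), because $\mathcal I(\theta_n)/n$ is bounded in probability (Section S1).

**Corollary 1.** *Under Assumptions 1–3, $Z(\theta_n)\to\mathrm N(0,I_m)$ in distribution under every sequence $(\theta_n)$. For every $\alpha\in(0,1)$,*

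$$
\sup_{\theta\in\Theta}\mathsf E\,\big|\mathrm P_\theta\{\theta\in\mathbb C(\alpha)\mid\mathcal D\}-(1-\alpha)\big|\to0.
$$

Let $\hat\theta$ be a global maximizer of $\ell$ over $\Theta$, and let $\bar\theta$ be a nearest point to it in $\Theta\cap n^{-1/2}\mathbb Z^m$. Define

$$
\tilde\theta=\bar\theta+\mathcal I(\bar\theta)^{-1}S(\bar\theta),
$$

which may lie outside $\Theta$. The rounding is Le Cam's device, and the use of an unconstrained step near a boundary follows Ketz (2018).

**Theorem 4.** *Under Assumptions 1–3, let $(\theta_n)$ be any sequence in $\Theta$. Write $\mathcal I=\mathcal I(\theta_n)$ and $Z=Z(\theta_n)$, and let $\Pi$ be the projection onto $\mathcal I^{1/2}(\Theta-\theta_n)$. Then, under $\theta_n$,*

$$
\mathcal I^{1/2}(\hat\theta-\theta_n)=\Pi Z+o_p(1),\qquad 2\{\ell(\hat\theta)-\ell(\theta_n)\}=\|Z\|^2-\|Z-\Pi Z\|^2+o_p(1).
$$

*Moreover, $\mathcal I^{1/2}(\tilde\theta-\theta_n)=Z+o_p(1)$ and $\mathcal I(\bar\theta)=\mathcal I+o_p(n)$.*

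At a fixed interior point, $\Pi Z=Z$ with probability tending to one. The maximum likelihood estimator is then asymptotically normal and efficient, and Wilks's theorem holds. Near the boundary, the likelihood ratio region for $\theta$ with chi-squared critical values is asymptotically conservative.

By contrast, $\tilde\theta$ is asymptotically normal along every sequence. For any $w\neq0$, the interval

$$
w^{\mathsf T}\tilde\theta\pm\{c_{1,1-\alpha}\,w^{\mathsf T}\mathcal I(\bar\theta)^{-1}w\}^{1/2}
$$

therefore has asymptotically correct coverage for $w^{\mathsf T}\theta$ uniformly on $\Theta$. In (2), this gives an interval for one variance that remains valid when the other is near zero.

## 5 Final remarks

Our results show that the exact likelihood of a sparse crossed model behaves classically without normal random effects. The reason is an ordering property of additive two-factor models. The argument does not extend directly to three factors, because no change of signs then makes all posterior interactions positive. Lemma 3 also uses that the response is binary.

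The proof of Theorem 3 uses the randomness of the design only to obtain (4). Whether (4) holds for every nonrandom design of bounded degree is a question we have not settled. Designs with a growing mean number of observations per level, such as those of Jiang (2025), are not covered.

Finally, we have not addressed computation or given numerical results. The score and information must in general be evaluated by simulation. The constant in Theorem 2 does not depend on $n$, but it is too crude for assessing sample sizes.

## Supplementary material

We write $\langle\cdot\rangle$ and $\operatorname{cov}_Y$ for expectation and covariance given the responses and the design. The degree of level $a$ is $d_a$.

### S1 Smoothness and proof of Lemma 1

Take $L=e^{d|u|}$ in Assumption 2. It follows that $g\mapsto\nabla F_\psi(g)$ is linear and bounded, uniformly in $\psi$, in the norm

$$
\|g\|_d=\sup_ue^{-d|u|}\max(|g|,|g'|,|g''|).
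$$

Functions that are bounded by $Ke^{d|u|}$, together with their first three derivatives, form a totally bounded set in $\|\cdot\|_{d+1}$. Hence $F_\psi(g)$ and $\nabla F_\psi(g)$ are continuous in $\psi$ uniformly over such a set. In particular, $F_\psi$ is weakly continuous in $\psi$.

For a nonempty row $i$, let

$$
L_i(u)=\prod_jh\{(2Y_{ij}-1)(x_{ij}^{\mathsf T}\beta+u+V_j)\},
$$

the product being over its observed cells. Then $\log L_i$ is $d_i$-Lipschitz, and the derivatives of $L_i$ in $(u,\beta,V)$ of order at most four are bounded by $Kd_i^4L_i$. Given $V$, the rows are independent with likelihoods $F_{1,\psi_1}(L_i)$.

Let $s_i$ be the gradient of $\log F_{1,\psi_1}(L_i)$ in $(\beta,\psi_1)$, with $s_i=0$ for an empty row. By Assumption 2, $s_i$ and its derivative in each $V_j$ are bounded by $e^{Kd_i}$. Applying the previous paragraph to $L_i/L_i(0)$ shows that, for bounded $d_i$, $s_i$ is continuous in $\theta$ uniformly in the responses, the covariates and $V$.

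Define $s_j$ for columns in the same way, conditioning on $U$ and differentiating in $\psi_2$ only. The coordinates of $M_1=\sum_is_i$ and $M_2=\sum_js_j$ are local sums. The two blocks of the score are

$$
S_1=\mathsf E(M_1\mid Y),\qquad S_2=\mathsf E(M_2\mid Y).\tag{S1}
$$

Given $V$, the $s_i$ are independent with mean zero, and so are the $s_j$ given $U$. Under the first condition in (4), Hoeffding's and Jensen's inequalities therefore show that

$$
n^{-1/2}M_1,\ n^{-1/2}M_2\ \text{and}\ n^{-1/2}S\ \text{are sub-Gaussian, uniformly in $n$ and $\theta$.}\tag{S2}
$$

That condition holds in probability under Assumption 1. Indeed, $N_\rho(a)$ is dominated by the size of generations $0,\dots,\rho$ of a branching process with binomial$(n,\lambda/n)$ offspring. Hence $\mathsf Ee^{tN_\rho(a)}$ is bounded for every $t$ and $\rho$.

*Proof of Lemma 1.* The exponential moments are clearly bounded. Consider one component, and write $\sigma=\tau^{1/2}$ and $A=\mathsf EL(\mu+\sigma\xi)$. The weights are bounded away from zero, so $A\le KF_\psi(L)$. By Jensen's inequality, $L(\mu)\le e^{Kd}A$. The derivatives with respect to the weight and $\mu$ are bounded by $A$. The derivative with respect to $\tau$ is

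$$
\frac{1}{2\sigma}\mathsf E\{\xi g'(\mu+\sigma\xi)\}=\frac12\mathsf E\Big\{\xi^2\int_0^1g''(\mu+s\sigma\xi)\,ds\Big\},
$$

and the right-hand side is continuous up to $\tau=0$.

If $\sigma d\le1$, the right-hand side is at most $L(\mu)\mathsf E(\xi^2e^{|\xi|})$ in absolute value. If $\sigma d>1$, the left-hand side is at most $d\,\mathsf E\{|\xi|L(\mu+\sigma\xi)\}$ in absolute value. In this expectation, the event $|\xi|\le K_0d$ contributes at most $K_0dA$. On its complement $d\sigma|\xi|\le\sigma\xi^2/K_0$, so the complement contributes at most $KL(\mu)$ when $K_0$ is large. In all cases the derivative is bounded by $e^{Kd}F_\psi(L)$. ∎

### S2 Proof of Theorem 1

Say a connected component has type $(k,l)$ if it consists of a central cell, $k$ other cells in the same row and $l$ other cells in the same column. Let $P^{kl}_\theta$ be the joint distribution of its covariates and responses. Define

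$$
G_1(u)=\mathsf Eh(x^{\mathsf T}\beta+u+V_1),\qquad G_2(v)=\mathsf Eh(x^{\mathsf T}\beta+U_1+v),
$$

where $x$ is also averaged. Both are smooth increasing diffeomorphisms from $\mathbb R$ onto $(0,1)$. By considering the event that all noncentral responses equal one, we see that the $P^{kl}_\theta$ determine

$$
F_1(f_1\circ G_1),\quad F_2(f_2\circ G_2),\quad \iint h(x^{\mathsf T}\beta+u+v)f_1\{G_1(u)\}f_2\{G_2(v)\}\,dF_1\,dF_2\tag{S3}
$$

for all polynomials $f_1,f_2$ and almost every $x$.

*Global identifiability.* Suppose $P^{kl}_\theta=P^{kl}_{\theta'}$ for all $k,l$. Let $A=G_{1,\theta'}^{-1}\circ G_{1,\theta}$ and $B=G_{2,\theta'}^{-1}\circ G_{2,\theta}$. By the first two quantities in (S3), $A$ and $B$ map the effect distributions under $\theta$ to those under $\theta'$. By the third,

$$
x^{\mathsf T}\beta+u+v=x^{\mathsf T}\beta'+A(u)+B(v)
$$

almost surely. Thus $A(u)-u$ and $B(v)-v$ are almost surely constant. The constants vanish because all effects have mean zero. Assumption 3 now gives $\theta=\theta'$.

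*Local identifiability.* Suppose every $P^{kl}_\theta$ has zero information in a direction $w$, and let a dot denote the derivative in that direction. The quantities in (S3) then have zero derivative. In particular,

$$
\dot F_1(f_1\circ G_1)+F_1\{f_1'(G_1)\dot G_1\}=0 .
$$

By Section S1, these identities extend from polynomials to $C^2[0,1]$. Take $f_1=g_1\circ G_1^{-1}$ with $g_1\in C_c^\infty(\mathbb R)$, and now let $A=\dot G_1/G_1'$. This gives $\dot F_1(g_1)=-F_1(Ag_1')$. Likewise $\dot F_2(g_2)=-F_2(Bg_2')$ with $B=\dot G_2/G_2'$.

Substitute these into the derivative of the third quantity in (S3). The terms containing $g_1'$ and $g_2'$ cancel, leaving

$$
\iint\{x^{\mathsf T}\dot\beta-A(u)-B(v)\}\,h'(x^{\mathsf T}\beta+u+v)\,g_1(u)g_2(v)\,dF_1\,dF_2=0.
$$

Hence $x^{\mathsf T}\dot\beta=A(u)+B(v)$ almost surely, and $A$ and $B$ are almost surely constant. Approximating $g(u)=u$ in $\|\cdot\|_1$ gives $0=\dot F_1(u)=-A$, and similarly $B=0$. Assumption 3 gives $w=0$.

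*Uniformity.* Let $\mathcal K$ be the compact set of triples $(\theta,\theta',w)$ with $\|w\|=1$ and $\theta'-\theta$ a nonnegative multiple of $w$. For a component of type $(k,l)$ with covariates $\mathbf x$ and response probabilities $p_\theta(y\mid\mathbf x)$, put

$$
\Delta_{kl}=\sum_y\Big\{\int_0^1w^{\mathsf T}\nabla p^{1/2}_{\theta+t(\theta'-\theta)}(y\mid\mathbf x)\,dt\Big\}^2.
$$

This is continuous in $\mathbf x$ and on $\mathcal K$. If $\theta'\ne\theta$, it is the squared Hellinger distance divided by $\|\theta'-\theta\|^2$. If $\theta'=\theta$, it is a quarter of the information in direction $w$. We have shown that at each point of $\mathcal K$ some $\mathsf E\Delta_{kl}$ is positive. By compactness, $\sum_{k,l\le k_0}\mathsf E\Delta_{kl}$ is bounded away from zero on $\mathcal K$ for some $k_0$.

A component of type $(k,l)$ has of order $n^{k+l+2}$ possible positions. Each is present and isolated with probability of order $n^{-(k+l+1)}$, so the expected count is of order $n$. Changing one cell changes the count by at most two, so its variance is $O(n)$ by the Efron–Stein inequality. The uniform law of large numbers now shows that, with probability tending to one, the sum of $\Delta_{kl}$ over these components is at least a positive multiple of $n$ throughout $\mathcal K$. Components are independent given $\mathcal D$, so their informations add and their Hellinger affinities multiply. Both claims follow. ∎

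### S3 Proofs of Lemmas 2 and 3 and Theorem 2

We use the following result (Fortuin et al., 1971; Karlin and Rinott, 1980). Suppose a distribution on $\mathbb R^n$ has a smooth positive density with respect to a product measure, and the off-diagonal second derivatives of the log-density are nonnegative. Then it is *associated*: any two square-integrable, coordinatewise nondecreasing functions have nonnegative covariance.

*Proof of Lemma 2.* A cell $(a,b)$ has linear predictor $\eta=x^{\mathsf T}\beta+T_a-T_b$. It contributes $y\eta-\log(1+e^\eta)$ to the log-density of the posterior with respect to the prior. The mixed derivative in $(T_a,T_b)$ is $h'(\eta)\ge0$. Thus the posterior is associated, and it remains so when reweighted by $e^{\pm T_c}$ for any level $c$. In particular, $C_{ab}\ge0$.

Let $\bar f=\sum_af_aW_a$ and $\bar g=\sum_ag_aW_a$. The functions $\bar f\pm f$ and $\bar g\pm g$ are nondecreasing. Adding the inequalities $\operatorname{cov}_Y(\bar f+f,\bar g\pm g)\ge0$ and $\operatorname{cov}_Y(\bar f-f,\bar g\mp g)\ge0$ gives (3).

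Finally, $\Gamma=\operatorname{var}(\sum_aW_a\mid Y)\le\langle\{\sum_a(W_a-\mathsf EW_a)\}^2\rangle$. The $W_a$ are independent with bounded fourth moments, so Jensen's inequality gives the moment bounds. ∎

*Proof of Lemma 3.* Put $t=x^{\mathsf T}\beta$, $L=h(t+T_a-T_b)$, $q=\langle L\rangle$ and $z_k=\operatorname{cov}_Y(W_k,L)$. The law of total covariance gives

$$
\mathsf E(C^+_{kl}\mid Y)=C_{kl}-\frac{z_kz_l}{q(1-q)}.
$$

We may assume $q\le1/2$. Otherwise, replace $L$ by $1-L=h(-t+T_b-T_a)$ and exchange $a$ and $b$.

Since $0\le(\log h)'\le1$, the function $Le^{-T_a}$ is nonincreasing in both $T_a$ and $T_b$. Association under the posterior reweighted by $e^{T_a}$ gives $\langle W_kL\rangle/q\le\langle W_ke^{T_a}\rangle/\langle e^{T_a}\rangle$. As $W_a-e^{T_a}$ is increasing,

$$
\frac{z_k}{q}\le\frac{\operatorname{cov}_Y(W_k,e^{T_a})}{\langle e^{T_a}\rangle}\le\frac{C_{ka}}{\langle e^{T_a}\rangle}.
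$$

Similarly, $Le^{T_b}$ is nondecreasing, and reweighting by $e^{-T_b}$ gives $z_k/q\ge-C_{kb}/\langle e^{-T_b}\rangle$. The product $-z_kz_l$ is positive only when $z_k$ and $z_l$ have opposite signs. Therefore

$$
-z_kz_l\le\frac{q^2(C_{ka}C_{lb}+C_{kb}C_{la})}{\langle e^{T_a}\rangle\langle e^{-T_b}\rangle}.
$$

Because $h(\eta)\le e^\eta$, association also gives $q\le e^t\langle e^{T_a}e^{-T_b}\rangle\le e^t\langle e^{T_a}\rangle\langle e^{-T_b}\rangle$. Together with $1-q\ge1/2$, this proves the claim. ∎

*Proof of Theorem 2.* Condition on all covariates, and let $R_a=\sum_k\{1+\operatorname{dist}(k,a)\}C_{ka}$. Adding the cell $(a,b)$ increases no distance, and the new distances satisfy

$$
1+\operatorname{dist}^+(k,l)\le\{1+\operatorname{dist}(k,a)\}+\{1+\operatorname{dist}(l,b)\}.
$$

The same holds with $a$ and $b$ exchanged. Lemma 3 thus gives

$$
\mathsf E(R^+\mid Y)\le R+4\nu(R_a\Gamma_b+R_b\Gamma_a).
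$$

By concavity, the conditional expected increase in $\log(1+R/n)$ is at most $4\nu(R_a\Gamma_b+R_b\Gamma_a)/(n+R)$. Summed over all cells, these bounds are at most $4\nu R\Gamma/(n+R)\le4\nu\Gamma$.

For $s\in[0,1]$, let $\mathcal D_s$ include each cell $e$ independently with probability $s\pi_e$. Let $f(\mathcal D)=\mathsf E\{\log(1+R/n)\mid\mathcal D\}$. Differentiating the polynomial $\mathsf Ef(\mathcal D_s)$ gives

$$
\frac{d}{ds}\mathsf Ef(\mathcal D_s)=\sum_e\frac{\pi_e}{1-s\pi_e}\,\mathsf E\big[1\{e\notin\mathcal D_s\}\{f(\mathcal D_s\cup e)-f(\mathcal D_s)\}\big]\le\frac{2\lambda}{n}\,4\nu\,\mathsf E\Gamma\le8\lambda\nu\omega.
$$

The last step uses that Lemma 2 holds for every design. At $s=0$ we have $R\le\omega n$, and integrating over $s$ completes the proof. ∎

### S4 Proof of Proposition 1

Terms of a local sum more than $2\rho$ steps apart are unconditionally independent. Hence

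$$
\operatorname{var}\Big(\sum_aX_a\Big)\le\sum_aN_{2\rho}(a)\,\mathsf EX_a^2.\tag{S4}
$$

By (4), $\max_aN_r(a)=O(\log n)$ for each $r$. Also $n^{-1}\sum_ae^{tN_r(a)}1\{N_r(a)>k\}\le K/k$ for each $t$ and $r$.

*Step 1: truncation.* By (S4), the terms with $N_{2\rho}(a)>k$ have a sum with variance at most $Kn/k$. Deleting them changes the characteristic functions and the normalized variances by $O(k^{-1/2})$ in mean. We may therefore assume that the $X_a$ and their Lipschitz constants are bounded by $K$. We may also assume that each level is within distance $\rho$ of at most $K$ retained indices $a$.

*Step 2: the conditional characteristic function.* Fix $r>2\rho$, let $\bar X_a=X_a-\langle X_a\rangle$, and define

$$
J=n^{-1/2}\sum_a\bar X_a,\qquad J_a=n^{-1/2}\sum_{b:\,\operatorname{dist}(a,b)\le r}\bar X_b,\qquad Q=n^{-1/2}\sum_a\bar X_aJ_a.
$$

Let $\varphi(t)=\langle e^{\mathrm itJ}\rangle$, $v=\langle J^2\rangle$ and $q=\langle Q\rangle$. Since $e^{\mathrm itJ}=e^{\mathrm it(J-J_a)}+\mathrm itJ_ae^{\mathrm itJ}+O(t^2J_a^2)$,

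$$
\varphi'(t)+tq\varphi(t)=\frac{\mathrm i}{\sqrt n}\sum_a\operatorname{cov}_Y(X_a,e^{\mathrm it(J-J_a)})-t\operatorname{cov}_Y(Q,e^{\mathrm itJ})+O\Big(t^2n^{-3/2}\sum_aN_r(a)^2\Big).\tag{S5}
$$

The last term tends to zero. The Lipschitz constants of $Q$ are $O(n^{-1}\log n)$, so (3) gives $\operatorname{var}(Q\mid Y)=O(\Gamma n^{-2}\log^2n)$, which tends to zero in mean.

The effects in $X_a$ and those in $J-J_a$ are more than $r-2\rho$ steps apart. By (3), the first term on the right of (S5) is therefore at most $K|t|\epsilon_r$, and $|v-q|\le K\epsilon_r$, where

$$
\epsilon_r=\min\Big\{\frac{R}{n(r-2\rho)},\frac{\Gamma}{n}\Big\}
$$

and $K$ does not depend on $r$. By (4) and Lemma 2, $\limsup_n\mathsf E\epsilon_r\to0$ as $r\to\infty$. It follows that $\varphi'(t)+tv\varphi(t)\to0$ in probability, uniformly for bounded $t$. Integrating the derivative of $e^{t^2v/2}\varphi(t)$ gives $\varphi(t)-e^{-t^2v/2}\to0$ in probability.

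*Step 3: the variance is nonrandom.* It suffices to show $\operatorname{var}(q)\to0$ for fixed $r$, since then $\mathsf E|v-\mathsf Ev|\to0$ by Step 2. We have

$$
q=n^{-1}\sum_{\operatorname{dist}(a,b)\le r}\big(\langle X_aX_b\rangle-\langle X_a\rangle\langle X_b\rangle\big).
$$

Deleting pairs with $\max\{N_r(a),N_r(b)\}>k$ changes $q$ by $O(1/k)$. We may thus assume each index is in at most $k$ pairs, and we let constants depend on $r$ and $k$.

Generate the responses from the effects and independent uniform variables. Assign to each level $c$ its effect and, if $c$ is a row, the uniform variables of its cells. These $n$ inputs are independent, and input $c$ affects only responses in cells meeting $c$.

Let $\langle\cdot\rangle_c$ be the posterior without those responses. Define $q_c$ like $q$, but with $\langle\cdot\rangle_c$ and without the boundedly many pairs that involve those responses. Then $q_c$ does not depend on input $c$. The inequality of Efron and Stein (1981) gives

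$$
\operatorname{var}(q)\le\sum_c\mathsf E(q-q_c)^2\le Kn^{-2}\sum_c(1+\mathsf E\Delta_c^2),\qquad\Delta_c=\sum_f|\langle f\rangle-\langle f\rangle_c|,\tag{S6}
$$

where $f$ ranges over the $X_a$ and $X_aX_b$ in the remaining pairs. Choosing signs, write $\Delta_c=\langle H\rangle-\langle H\rangle_c$ with $H=\sum_f\pm f$. For fixed data, $H$ is $K$-Lipschitz in each effect. Let $L_c\le1$ be the product of the likelihood factors of the cells meeting $c$.

First, $\Delta_c=\operatorname{cov}_c(H,L_c)/\langle L_c\rangle_c$. By (3) and the Cauchy–Schwarz inequality, $\Delta_c^2\le K\Gamma^{(c)}/\langle L_c\rangle_c$, where $\Gamma^{(c)}$ is $\Gamma$ for the reduced design. Now $\langle L_c\rangle_c$ is the conditional probability of the omitted responses given the others, so its reciprocal has conditional mean $2^{d_c}$. Hence $\mathsf E\Delta_c^2\le K2^{d_c}n$. Levels with $d_c>D$ therefore contribute at most $K/D$ to (S6).

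Second, suppose $d_c\le D$. Since $\langle H\rangle_c=\langle H/L_c\rangle/\langle1/L_c\rangle$ and $1/L_c\ge1$, we have $\Delta_c\le|\operatorname{cov}_Y(H,1/L_c)|$. For $A>1$, the function $\min(1/L_c,A)$ is $AD$-Lipschitz in each of the effects within one step of $c$. The remainder is at most $L_c^{-2}/A$. Thus

$$
\Delta_c\le KAD\sum_{a:\,\operatorname{dist}(a,c)\le1}\Gamma_a+KA^{-1}\Gamma^{1/2}\langle L_c^{-4}\rangle^{1/2}.
$$

The exponential moments of the effects bound $\mathsf EL_c^{-8}$ by a constant depending on $D$. The last term therefore has second moment at most $K_Dn/A^2$. For the first term, $\Gamma_a\le(\Gamma C_{aa})^{1/2}$, so Hölder's inequality and Lemma 2 give

$$
\mathsf E\sum_a\Gamma_a^2\le\mathsf E\Big\{\Gamma^{3/2}\Big(\sum_aC_{aa}^2\Big)^{1/4}\Big\}\le Kn^{7/4}.
$$

Degrees are $O(\log n)$, so the first term contributes $o(1)$ to (S6). We conclude that $\limsup_n\operatorname{var}(q)\le K/D+K_D/A^2$. Letting $A\to\infty$ and then $D\to\infty$ proves the conditional statement.

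*Step 4: the unconditional statement.* Repeat (S5) under the unconditional distribution, centring at $\mathsf EX_a$ and taking $r=2\rho$. The first term on the right vanishes by independence. Also $\mathsf EQ=\operatorname{var}(M)/n$, and $\operatorname{var}(Q)\to0$ by (S4). Integration as in Step 2 gives the claim. ∎

### S5 Proof of Theorem 3

Fix $\varepsilon>0$ and finitely many sequences of parameters. By Section S1, Theorem 2 and Markov's inequality, there are constants such that, for each large $n$, the following holds with probability at least $1-\varepsilon$. The design satisfies the first bound in (4) for all integers $t$ and $\rho$, and $\mathsf E\{\log(1+R/n)\mid\mathcal D\}$ is bounded at each of the chosen parameters. It therefore suffices to argue along nonrandom designs satisfying (4) at the parameters used below. We drop the index $n$.

*Part (i).* Let $M=t^{\mathsf T}(M_1^{\mathsf T},M_2^{\mathsf T})^{\mathsf T}$. By (S1) and Proposition 1,

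$$
e^{-\operatorname{var}(M)/(2n)}=\mathsf E(e^{\mathrm it^{\mathsf T}S/\sqrt n})\,e^{-v_n/2}+o(1).
$$

The claim follows because $v_n$ is bounded and $\operatorname{var}(M)/n-v_n=t^{\mathsf T}\mathcal It/n$.

*Part (ii).* Write $A\simeq B$ if $A-B$ is a nonrandom sequence plus $o_p(1)$. Split $\delta=(\delta_1,\delta_2)$ according to the blocks $(\beta,\psi_1)$ and $\psi_2$. Let $\theta^*=\theta+n^{-1/2}(\delta_1,0)$, which is in $\Theta$. We move from $\theta$ to $\theta^*$ and then to $\theta'$.

*Step 1: the first move.* The distribution of $V$ is the same under $\theta$ and $\theta^*$. The likelihood ratio for $(Y,V)$ is therefore $\Lambda=\prod_i(1+\varepsilon_i)$, where the $\varepsilon_i$ are independent with mean zero given $V$. By Section S1,

$$
\varepsilon_i=n^{-1/2}(\delta_1^{\mathsf T}s_i+\gamma_i),\qquad|\gamma_i|\le e^{Kd_i},
$$

and $\gamma_i\to0$ uniformly over rows of bounded degree. Hence $n^{-1}\sum_i\sup\gamma_i^2\to0$, $\max_i\sup|\varepsilon_i|\to0$ and $\sum_i\sup\varepsilon_i^2=O(1)$.

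For every real $p$, $\mathsf E\{(1+\varepsilon_i)^p\mid V\}\le1+K_p\sup\varepsilon_i^2$. Thus $\mathsf E\Lambda^p$ is bounded, which gives mutual contiguity.

Let $J=n^{-1/2}\delta_1^{\mathsf T}M_1$. The $\gamma_i$ are conditionally independent with mean zero, so $\sum_i\varepsilon_i=J+o_p(1)$. By (S4), $\sum_i\varepsilon_i^2=\operatorname{var}(J)+o_p(1)$. Expanding $\log\Lambda$ and using (S2),

$$
\Lambda-e^{J-\operatorname{var}(J)/2}\to0\quad\text{in }L^2.\tag{S7}
$$

The likelihood ratio for $Y$ is $\langle\Lambda\rangle$. By Proposition 1, $J-\langle J\rangle$ is conditionally asymptotically normal with nonrandom variance. By (S2), its exponential moments are bounded. Therefore

$$
\ell(\theta^*)-\ell(\theta)\simeq\langle J\rangle=n^{-1/2}\delta_1^{\mathsf T}S_1(\theta).
$$

Now let $H$ be a local sum that depends on the effects only through $V$, and put $\bar H=n^{-1/2}(H-\langle H\rangle)$. By Proposition 1 and the Cramér–Wold device, $(\bar H,J-\langle J\rangle)$ is conditionally asymptotically normal with nonrandom covariance matrix. By (S4) and (S2), $\bar He^{J-\langle J\rangle}$ is bounded in $L^{4/3}$. Hence (S7) gives

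$$
n^{-1/2}\{\mathsf E_{\theta^*}(H\mid Y)-\mathsf E_\theta(H\mid Y)\}=\langle\bar H\Lambda\rangle/\langle\Lambda\rangle\simeq0,\tag{S8}
$$

since the ratio differs by $o_p(1)$ from that nonrandom covariance.

*Step 2: the second move.* Apply Step 1 at $\theta^*$ with rows and columns exchanged. This gives mutual contiguity and

$$
\ell(\theta')-\ell(\theta^*)\simeq n^{-1/2}\delta_2^{\mathsf T}S_2(\theta^*).
$$

It remains to compare $S_2(\theta^*)$ with $S_2(\theta)$. Let $H(\theta)=\mathsf E_\theta\{\delta_2^{\mathsf T}M_2(\theta)\mid Y,V\}$, so that $\delta_2^{\mathsf T}S_2(\theta)=\mathsf E_\theta\{H(\theta)\mid Y\}$.

Given $(Y,V)$, the $U_i$ are independent with distributions proportional to $L_i\,dF_1$. The term of $H(\theta)$ for column $j$ therefore depends only on the subgraph within two steps of $j$. It is bounded by $e^{Kd_j}$. Its derivative in any $V_k$ is a conditional covariance of $\delta_2^{\mathsf T}s_j$ with a sum of at most $d_j$ bounded variables. Thus $H(\theta)$ is a local sum.

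For bounded $d_i$, the functions $L_i/L_i(0)$ are equicontinuous with a common exponential envelope. The conditional distribution of $U_i$ is hence weakly continuous in $\theta$, uniformly in $(Y,V)$. Together with the continuity of $s_j$, this shows that the terms of $H(\theta^*)-H(\theta)$ tend to zero uniformly over columns with bounded $N_2(j)$. By (S4) and (4),

$$
\operatorname{var}_{\theta^*}\{H(\theta^*)-H(\theta)\}=o(n).
$$

Using this, contiguity and (S8),

$$
n^{-1/2}\delta_2^{\mathsf T}S_2(\theta^*)\simeq n^{-1/2}\mathsf E_{\theta^*}\{H(\theta)\mid Y\}\simeq n^{-1/2}\delta_2^{\mathsf T}S_2(\theta).
$$

*Step 3: the constant.* We have shown that $\ell(\theta')-\ell(\theta)=n^{-1/2}\delta^{\mathsf T}S+c_n+o_p(1)$ for nonrandom $c_n$. Mutual contiguity makes $(c_n)$ bounded. Take any subsequence along which $c_n\to c$ and $\delta^{\mathsf T}\mathcal I\delta/n\to\sigma^2$. By part (i), the log-likelihood ratio tends to $\mathrm N(c,\sigma^2)$. Le Cam's first lemma gives $c=-\sigma^2/2$, which completes the proof. ∎

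### S6 Proof of Theorem 4

We follow the approach of Ibragimov and Has'minskii (1981). Restrict attention to designs satisfying the conclusion of Theorem 1 and the first bound in (4). For $\delta\in n^{1/2}(\Theta-\theta_n)$, let

$$
\zeta(\delta)=\exp\big[\{\ell(\theta_n+n^{-1/2}\delta)-\ell(\theta_n)\}/(2m)\big].
$$

A change of measure and (S2) give $\mathsf E\|\nabla\zeta(\delta)\|^{2m}\le K$. Partition the range of $\delta$ into boxes with sides between $1/2$ and $1$. By Morrey's inequality, the Hölder constant of $\zeta$ with exponent $1/2$ on each box has a bounded moment of order $2m$.

Consider a box at distance $D$ from the origin, and an $\eta$-net in it with at most $K\eta^{-m}$ points. At each point, Theorem 1 gives $\mathrm P(\zeta\ge1/2)\le2^me^{-cD^2}$. The probability that $\zeta\ge1$ somewhere in the box is therefore at most

$$
K\eta^{-m}e^{-cD^2}+K\eta^m .
$$

Choose $\eta^{2m}=e^{-cD^2}$ and sum over distant boxes. Since $\zeta\ge1$ at its maximizer, this shows $n^{1/2}(\hat\theta-\theta_n)=O_p(1)$.

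The Hölder bound also makes $\zeta$ stochastically equicontinuous, so the expansion in Theorem 3(ii) is uniform over bounded $\delta$. Its quadratic part is uniformly strongly concave by Theorem 1. Maximizing it over the convex set $n^{1/2}(\Theta-\theta_n)$ gives the first two claims.

Next, let $\theta_n'=\theta_n+O(n^{-1/2})$ be nonrandom and in $\Theta$. Expand $\ell(\theta_n'+n^{-1/2}\delta)-\ell(\theta_n')$ by Theorem 3(ii), once around $\theta_n$ and once around $\theta_n'$. By contiguity,

$$
n^{-1/2}\delta^{\mathsf T}\{S(\theta_n')-S(\theta_n)+\mathcal I(\theta_n'-\theta_n)\}-\frac1{2n}\delta^{\mathsf T}\{\mathcal I(\theta_n')-\mathcal I\}\delta=o_p(1).
$$

The admissible $\delta$ include a unit cube with a vertex at the origin, and finitely many points of such a cube determine a quadratic polynomial. Hence

$$
S(\theta_n')=S(\theta_n)-\mathcal I(\theta_n'-\theta_n)+o_p(n^{1/2}),\qquad\mathcal I(\theta_n')=\mathcal I+o_p(n).
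$$

With arbitrarily high probability, $\bar\theta$ is one of a bounded number of such points $\theta_n'$. Both relations thus hold at $\bar\theta$, and substituting them into the definition of $\tilde\theta$ proves the remaining claims. ∎
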